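\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\VV}{\mathcal V}
\newcommand{\GG}{\mathcal G}
\newcommand{\Half}{\mathfrak H}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\per}{\operatorname{per}}
\newcommand\smallmat[4]{\left(\begin{smallmatrix}
{#1}&{#2}\\{#3}&{#4}\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
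\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title[Paramodular forms on the compact twist]
{Paramodular forms as $p$-adic series on the compact twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ge5$ divide $N$ exactly once. We prove that paramodular forms of
level $N$ are the same as algebraic modular forms on the compact twist of
$\GSp(4)$ whose values are $p$-adic power series that continue analytically
and satisfy one involution condition. The isomorphism respects products and
Hecke operators. It holds in every weight, including weight two, where the
correspondence of Ihara and Ibukiyama has no classical counterpart.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $K(N)$ be the paramodular group of level $N$, the stabilizer in
$\Sp(4,\Q)$ of the lattice $\Z\oplus\Z\oplus\Z\oplus N\Z$. Its forms of
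weight two are the ones that Brumer and Kramer~\cite{BK} match with abelian
surfaces of conductor $N$; see~\cite{BCGP} for modularity theorems. They are
also the hardest to compute.

In weights $k\ge3$ there is a purely arithmetic description. Fix a prime $p$
that divides $N$ exactly once, and let $G'$ be the similitude group of a
definite binary hermitian form over the quaternion algebra ramified at $p$
and $\infty$. This is the compact twist of $\GSp(4)$. Ihara~\cite{Ih} asked
for an analogue of Eichler's correspondence for $G'$. Ibukiyama~\cite{Ib}
conjectured that, apart from lifts, paramodular newforms match algebraic
modular forms on the non-principal genus of $G'$. This is now a
theorem~\cite{vH,RW,DPRT}, and the tables of~\cite{ALRTV} rest on it.

That correspondence has two limitations. It matches Hecke eigenvalues rather
than forms, so it does not see multiplication. And it omits weight two,
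because no finite dimensional representation of $G'(\R)$ has the required
infinitesimal character. Weight two has instead been studied through Fourier
expansions~\cite{PY}. Aoki, Ibukiyama and Poor~\cite{AIP} showed that this
approach is complete: a formal series of Jacobi forms that satisfies one
involution condition is a paramodular form.

We remove both limitations by letting the algebraic modular forms take values
in $p$-adic power series. The statement has the same shape as that
of~\cite{AIP}, with a supersingular point in place of the cusp.
\smallskip

Let $\sigma$ be the conjugation of the unramified quadratic extension
$\Q_{p^2}$, whose integers are $\Z_{p^2}$. Let $\psi$ be the alternating form
with $\psi(e_1,e_2)=1$ and $\psi(e_3,e_4)=p$, for which
$\langle e_1,e_2\rangle\perp\langle e_3,e_4\rangle$. Then $G'(\Q_p)$ is the
group of similitudes of $\psi$ of the form
$$
g=\begin{pmatrix}A&pB\\B^\sigma&A^\sigma\end{pmatrix},
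\qquad A,B\in M_2(\Q_{p^2}).
$$
It acts birationally on the quadric of matrices $X=\smallmat{\alpha}{b}{a}{\beta}$
over $\C_p$ with $\det X=-p$, and on functions, by
\begin{gather*}
g\langle X\rangle=(AX+pB)\,j(g,X)^{-1},\qquad j(g,X)=B^\sigma X+A^\sigma,\\
(f|_kg)(X)=\det j(g,X)^{-k}f(g\langle X\rangle).
\end{gather*}
The non-principal genus belongs to the subgroup $U_2$ where
$A\in\GL(2,\Z_{p^2})$ and $B\in M_2(\Z_{p^2})$. Let $w$ be the element with
$A=0$ and $B=\smallmat0{-1}{1/p}0$. Then $w^2=-1$ and
\begin{equation}\label{eqw}
w\langle X\rangle=-\begin{pmatrix}\alpha&pa\\ b/p&\beta\end{pmatrix},
\qquad \det j(w,X)=-1 .
\end{equation}
Put $h=\frac{p-1}2$ and $r=|p|^{1/(h+1)}$, and define affinoids in the quadric:
\begin{align*}
\DD&=\{X:\ |a|,|b|,|\alpha|,|\beta|\le r\},\\
\HH&=\{X:\ r\le|a|\le1,\ \ |1-a^{p-1}|=1,\ \ |a^h\alpha|,|a^h\beta|\le|p|\},\\
\ZZ&=\{X\in\HH:\ |a|=1\}.
\end{align*}
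The group $U_2$ preserves $\DD$, and $w$ preserves $\ZZ$. Set $\Omega=\DD\cup\HH$.

Let $K$ be a compact open subgroup of $G'(\A_f^p)\cong\GSp(4,\A_f^p)$. Define
$\RR_k(K)$ to be the space of families $f=(f_g)$ of analytic functions on
$\DD$, indexed by $g\in G'(\Q)\backslash G'(\A_f)/K$, such that for all $g$
\begin{enumerate}
\item[(i)] $f_{g\kappa}=f_g|_k\kappa$ for all $\kappa\in U_2$;
\item[(ii)] $f_g$ continues analytically to $\Omega$;
\item[(iii)] $f_{gw}=f_g|_kw$ on $\ZZ$.
\end{enumerate}
By (i), $f$ amounts to one power series for each of the finitely many classes
in the non-principal genus. We call (iii) the \emph{involution condition}.
Hecke operators away from $p$ act by right translation of $g$. Let $K_N$ be
the product of the local paramodular groups of level $N$ at the primes other
than $p$, and fix an isomorphism $\C\cong\C_p$.

\begin{theorem}[Main Theorem]\label{thmainintro}
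Let $p\ge5$ be a prime that divides $N$ exactly once. There is an isomorphism
of graded rings
$$
\bigoplus_{k\ge0}M_k(K(N))\ \longrightarrow\ \bigoplus_{k\ge0}\RR_k(K_N)
$$
that commutes with the Hecke operators away from $p$.
\end{theorem}

Thus $M_2(K(N))$ is described exactly, in characteristic zero, by the compact
twist, and so is the Satake compactification of the paramodular threefold.
Theorem~\ref{thmain} also allows vector valued weights and any level away
from $p$.

For Shimura curves the analogous statement is the uniformization of
\v Cerednik and Drinfeld~\cite{Ce,Dr}, which works because the whole special
fiber is supersingular. On the paramodular threefold the supersingular locus
is only a curve~\cite{Yu}. The uniformization of Rapoport and Zink~\cite{RZ}
therefore covers only a small tube, and it gives a map in one direction.
Evaluating forms at supersingular points is also the idea of Serre~\cite{Se},
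Ghitza~\cite{Gh} and Howe~\cite{Ho}. The new point here is surjectivity:
every series defined on a thin, explicit part of the tube is a classical
form. We prove this by a maximum principle, as in the pseudoconcavity of
Andreotti and Grauert~\cite{AG}, and a count of dimensions, as in~\cite{Ao,AIP}.
\smallskip

Reducing modulo $p$ gives a finite problem in weight two, in the spirit of
Mestre's method of graphs~\cite{Mes}. Let $\VV$ be the five dimensional space
of polynomials of degree at most one in $a,b,\alpha,\beta$ over
$\overline\F_p$. The group $U_2$ acts on $\VV$ by $|_2$, reduced modulo $p$
and modulo terms of degree two or more. For $v\in\VV$ let $c(v)$ be its
constant term and $d(v)$ its coefficient of $a$. For $t\in\Z_p$ let
$n(t)\in U_2$ have $A=1$ and $B=\smallmat0t00$. Let $\GG(N)$ be the space of
functions $v:G'(\Q)\backslash G'(\A_f)/K_N\to\VV$ with
$v_{g\kappa}=v_g|_2\kappa$ for $\kappa\in U_2$ such that, for every $g$,
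\begin{equation}\label{eqgraph}
\sum_{t=0}^{p-1}d_t=0,\quad
\sum_{t=0}^{p-1}(c_t-td_t)=c(v_g),\quad
\sum_{t=0}^{p-1}(2tc_t-t^2d_t)=d(v_g),
\end{equation}
where $c_t=c(v_{gn(t)w})$ and $d_t=d(v_{gn(t)w})$.

\begin{cor}\label{corintro}
Let $p\ge7$ divide $N$ exactly once. The space $M_2(K(N))$ has a Hecke stable
lattice whose reduction embeds Hecke equivariantly in $\GG(N)$. In particular
$\dim M_2(K(N))\le\dim\GG(N)$, and every system of Hecke eigenvalues of
weight two occurs modulo $p$ in $\GG(N)$.
\end{cor}

For $N=p$ this is a linear system in about $5p^2/2880$ unknowns, and it
involves no Fourier expansions.

\section{Notation.}\label{secnotation}

Throughout, $p\ge5$. Write $\OO$ for the integers of $\C_p$ and $\F$ for its
residue field. Fix $\pi\in\OO$ with $\pi^{h+1}=p$, so that $|\pi|=r$. The
hypothesis $p\ge5$ gives
\begin{equation}\label{eqr}
|p|<r^2,\qquad r<|p|^{1/(p-1)} .
\end{equation}
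The supremum norm on an affinoid $U$ is $|\cdot|_U$, and a bar denotes
reduction. Put $E=\smallmat0010$.

Let $G=\GSp(4)$, and let $\nu$ denote the multiplier of $G$ or $G'$. Let
$K_p\subseteq G(\Q_p)$ be the paramodular group of level $p$. Call
$K\subseteq G(\A_f^p)$ \emph{small} if it lies in a principal congruence
subgroup of level at least $3$. For small $K$ let $\Sh_K$ be the Siegel
threefold of level $KK_p$ over $\C\cong\C_p$. The Hodge filtration in the
first de Rham homology of the universal abelian surface is a bundle $\FF$ of
rank two. For an algebraic representation $\rho$ of $\GL(2)$, a section of
$\omega^\rho$ is a function on bases $\mathbf e$ of $\FF$ with
$F(\mathbf eu)=\rho(u)^{-1}F(\mathbf e)$. Set
$M_\rho(K)=H^0(\Sh_K,\omega^\rho)$, and define $M_\rho(K)$ for other $K$ by
taking invariants. This fixes the normalization of the Hecke operators. By
Koecher's principle these are the usual spaces of modular forms, and
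$M_{\det^k}(K_N)=M_k(K(N))$. Define $\RR_\rho(K)$ by (i)--(iii) with
$(f|g)(X)=\rho(j(g,X))^{-1}f(g\langle X\rangle)$. We write $k$ for $\det^k$.

Let $L_2$ and $L_1$ be the lattices with bases $e_1,e_2,e_3,e_4$ and
$e_1,e_2,e_3,e_4/p$. Their stabilizers in $G'(\Q_p)$ are $U_2$ and the group
$U_1$ of the principal genus. The intersection $U_0=U_1\cap U_2$ is cut out of
$U_2$ by $A_{12}\equiv0\bmod p$. By the theory of the Bruhat--Tits
tree~\cite{Ti}, we have $U_1=U_0\cup U_0wU_0$, and $U_2$ and $w$ generate the
group of all elements of $G'(\Q_p)$ with unit multiplier.

The components of $\Sh_K$ are indexed by
$\Q_{>0}\backslash\A_f^\times/\nu(K)\Z_p^\times$. The neutral one is
$Y_K=\Delta_K\backslash\Half_2$, where $\Half_2$ is the Siegel upper half
space and $\Delta_K=\Sp(4,\Q)\cap KK_p$. The multiplier maps
$G'(\Q)\backslash G'(\A_f)/K$ onto the same index set. By strong
approximation each fiber is one orbit of the group generated by $U_2$ and
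$w$. Let $M^0_\rho(K)$ and $\RR^0_\rho(K)$ be the direct summands supported
on the neutral component and the neutral fiber.

Let $K$ be the principal congruence subgroup of a level $M\ge3$ prime to $p$,
and put $m=\#\Sp(4,\Z/M\Z)$. By the mass formula for the principal
genus~\cite{HI}, the number of $U_1$-orbits in the neutral fiber is
\begin{equation}\label{eqmass}
H_K=\frac{(p-1)(p^2+1)}{5760}\,m .
\end{equation}
For even $k$ we have $\dim M_k(\Sp(4,\Z))\sim k^3/8640$ by~\cite{Ig}. The
covolume of $K(p)$ is $p^2+1$ times that of $\Sp(4,\Z)$, and
$-1\notin\Delta_K$. So proportionality~\cite{Mu} gives
\begin{equation}\label{eqclassical}
\dim M_k^0(K)\sim\frac{(p^2+1)\,m}{17280}\,k^3 .
\end{equation}
Finally we use the theorem of~\cite{BMS}: subgroups of finite index in
$\Delta_K$ are congruence subgroups, and they have finite abelianization.

\section{The Involution Condition.}

We first describe the three affinoids. In the coordinates $x=X/\pi$ the
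equation of $\DD$ is $\det x=-p/\pi^2$. By~\eqref{eqr} its reduction is the
cone $\det x=0$, which is integral. So $\DD$ is connected, and its functions
bounded by $1$ are the restricted power series in $x$ over $\OO$.

The coordinates $a$, $a^h\alpha/p$, $a^h\beta/p$ identify $\HH$ with the
product of two unit disks and the connected affinoid
$\HH_0=\{r\le|a|\le1,\ |1-a^{p-1}|=1\}$. On $\HH$ we have $b=(p+\alpha\beta)/a$, so
\begin{equation}\label{eqdelta}
|\alpha|,\ |\beta|,\ |b|\le\delta,\qquad\text{where }
\delta=|p|\,|a|^{-h}\le r .
\end{equation}
Also $\DD\cap\HH=\{X\in\DD:|a|=r\}$. Hence $\Omega$ is smooth and connected,
and the identity theorem holds on it.

\begin{lemma}\label{lemstable}
The group $U_2$ preserves $\DD$, the group $U_0$ preserves $\Omega$, and the
group $U_1$ preserves $\ZZ$. In each case $|\det j(\kappa,X)|=1$.
\end{lemma}
\begin{proof}
For $\kappa\in U_2$ and $X\in\DD$ the matrix $j(\kappa,X)$ is in $\GL(2,\OO)$.
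Since $|p|\le r$, the first claim follows.

Let $\kappa\in U_0$ and $X\in\HH$ with $|a|>r$. Work modulo the ideal
$\{|x|\le\delta\}$, which contains $p$ but not $a$. Then $X\equiv aE$, and
$j(\kappa,X)$ is lower triangular with diagonal entries
$A_{11}^\sigma+aB_{12}^\sigma$ and $A_{22}^\sigma$. The equations
$\psi(\kappa e_1,\kappa e_2)=\nu(\kappa)$ and $\psi(\kappa e_2,\kappa e_4)=0$
show that, modulo $p$, we have $A_{11}A_{22}\equiv\nu(\kappa)$ and
$u=(A_{22}B_{12})^\sigma\in\F_p$. So $\nu(\kappa)+ua$ is a unit, as is
$\det j(\kappa,X)$, and
$$
\kappa\langle X\rangle\equiv a'E,\qquad
a'=\frac{A_{22}A_{22}^\sigma\,a}{\nu(\kappa)+ua}.
$$
Here $|a'|=|a|$, and $\bar a\mapsto\bar a'$ is a M\"obius transformation over
$\F_p$. Thus $U_0$ preserves $\HH\setminus\DD$ and $\ZZ$.

On $\ZZ$ we have $b/p\equiv1/a\bmod p$. So $w$ preserves $\ZZ$
by~\eqref{eqw}, and $U_0$ and $w$ generate $U_1$.
\end{proof}

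\begin{lemma}\label{lemdomain}
Let $f\in\RR_\rho(K)$. Then $f_{g\kappa}=f_g|\kappa$ holds on $\Omega$ for
$\kappa\in U_0$, and on $\ZZ$ for $\kappa\in U_1$. The map $f\mapsto f_1$ is
injective on $\RR^0_\rho(K)$. In particular $\bigoplus_k\RR_k^0(K)$ is an
integral domain.
\end{lemma}
\begin{proof}
The first claim follows from (i) and the identity theorem, and the second
then follows from (iii). If $f_g=0$ then $f_{g\kappa}=0$ for $\kappa\in U_2$,
and $f_{gw}=0$ by the identity theorem. These translations act transitively
on the neutral fiber. Lastly, the functions on $\DD$ form an integral domain.
\end{proof}

\section{Uniformization.}

In this section we map $M_\rho(K)$ into $\RR_\rho(K)$. Give
$W(\F)[1/p]^4$ the Frobenius
$$
\mathsf Fe_1=e_3,\quad \mathsf Fe_2=e_4,\quad
\mathsf Fe_3=pe_1,\quad \mathsf Fe_4=pe_2 .
$$
The Verschiebung $\mathsf V$ is given by the same formulas. With $\psi$, this
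is the covariant isocrystal of a polarized supersingular abelian surface,
whose self quasi-isogenies respecting the polarization up to a scalar form
$G'(\Q)$. The lattices $L_1$, $\mathsf FL_1$ and $L_2$ are Dieudonn\'e
modules, and $\psi$ is perfect on $L_1$.

Let $\MM$ be the generic fiber over $\C_p$ of the Rapoport--Zink space for
this isocrystal at paramodular level. It classifies $p$-divisible groups with
a polarization of degree $p^2$ and a \emph{framing}, that is, a quasi-isogeny
modulo $p$ to the fixed group that respects polarizations up to a scalar. We
use two results from Chapters 5 and 6 of~\cite{RZ}.
\begin{itemize}
\item The Hodge filtration defines an \'etale, $G'(\Q_p)$-equivariant map
$\per$ from $\MM$ to the variety of isotropic planes in $\C_p^4$.
\item For small $K$ there is an \'etale map
$\Theta:\MM\times G(\A_f^p)/K\to\Sh_K^{\rm an}$, invariant under $G'(\Q)$ and
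compatible with the action of $G(\A_f^p)$ on the tower. It identifies
$\Theta^*\FF$, equivariantly, with the pullback of the tautological plane
by $\per$.
\end{itemize}
Let $\Pi_X$ be the plane spanned by the columns of $\binom X1$. It is
isotropic because $\det X=-p$, and
$g\binom X1=\binom{g\langle X\rangle}1j(g,X)$.

\begin{prop}\label{propsection}
There is a map $s:\Omega\to\MM$ with $\per(s(X))=\Pi_X$, such that
$s(\kappa\langle X\rangle)=\kappa s(X)$ for $\kappa\in U_2$ and $X\in\DD$,
and $s(w\langle X\rangle)=ws(X)$ for $X\in\ZZ$.
\end{prop}
\begin{proof}
Let $S$ be the ring of functions bounded by $1$ on one of our affinoids.
By~\eqref{eqr} the ideal $\pi S$ has topologically nilpotent divided powers.
So the Grothendieck--Messing theorem~\cite[V.1.6]{Me} applies: lifts to $S$
of a polarized $p$-divisible group over $S/\pi S$ correspond to isotropic
direct summands of its crystal on $S$ that lift the Hodge filtration.
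Framings lift uniquely.

Over $\DD$ take the constant group with Dieudonn\'e module $L_2$. Its Hodge
filtration is spanned by $e_3$ and $e_4$, and $\Pi_X$ lifts it because
$X\equiv0\bmod\pi$. This defines $s$ on $\DD$. Since $U_2$ acts by
automorphisms of the constant group, $s$ commutes with $U_2$.

Over $\HH$ we use the family of Moret-Bailly~\cite{MB}. The group with module
$\mathsf FL_1$ has Frobenius kernel $\alpha_p^2$, and its Lie algebra
$\mathsf FL_1/pL_1$ has the basis $e_2,e_3$. Over $\F[a]$ let $\mathbb X_a$
be its quotient by the subgroup $\alpha_p$ tangent to $e_3+ae_2$. It is
framed, and it maps by an isogeny of degree $p$ to the group with module
$L_1$, from which it inherits a polarization of degree $p^2$. We claim that
its crystal on the $p$-adic completion of $W(\F)[a]$, and its Hodge
filtration modulo $p$, are
$$
L(a)=\langle e_1',e_2,e_3,e_4\rangle
\quad\text{and}\quad
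\langle e_3+ae_2,\ e_4\rangle,
\qquad\text{where } e_1'=e_1+\frac{a^p}{p}\,e_4 .
$$
At closed points this is Dieudonn\'e theory, since $\mathsf Ve_1'=e_3+ae_2$
for a Teichm\"uller lift $a$. The crystal is a locally free lattice between
the constant ones $\mathsf FL_1$ and $L_1$, and $\F[a]$ is reduced. So the
closed points determine both the lattice and the filtration.

Pull $\mathbb X_a$ back to $S/\pi S$ by the coordinate $a$ of $\HH$. In the
basis of $L(a)$ the columns of $\binom X1$ are
$$
e_3+ae_2+\alpha e_1'-\frac{a^p\alpha}{p}\,e_4,\qquad
\Bigl(1-a^{p-1}-\frac{a^{p-1}\alpha\beta}{p}\Bigr)e_4+be_1'+\beta e_2 .
$$
By~\eqref{eqdelta} the functions $\alpha$, $\beta$, $b$ and
$a^{p-1}\alpha\beta/p$ lie in $\pi S$, and $a^p\alpha/p$ lies in $S$. Also
$1-a^{p-1}$ is a unit of $S$. So these columns span a direct summand that
lifts the Hodge filtration. This defines $s$ on $\HH$. On $\DD\cap\HH$ we
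have $a\equiv0\bmod\pi$ and $L(0)=L_2$, so the two definitions agree.

The element $w$ preserves $\mathsf FL_1$ and sends $e_3+ae_2$ to $e_2-ae_3$.
So it carries $\mathbb X_a$ to $\mathbb X_{-1/a}$. On $\ZZ$ we have
$-b/p\equiv-1/a\bmod\pi$. Hence $ws(X)$ and $s(w\langle X\rangle)$ are lifts
of the same framed group with the same filtration, and they coincide.
\end{proof}

For $g=(g_p,g^p)\in G'(\A_f)$ define
$$
\theta_g:\Omega\to\Sh_K^{\rm an},\qquad \theta_g(X)=\Theta(g_ps(X),g^p).
$$
As a section of an \'etale map, $s$ is \'etale, and so is $\theta_g$. Choose
the level structure of the base point so that $\theta_1$ lands in $Y_K$. Then
$\theta_g$ lands in the component indexed by $\nu(g)$. For $F\in M_\rho(K)$
let $f_g(X)$ be the value of $F$ at $\theta_g(X)$ on the basis
$g_p\binom X1$ of $\FF$. Proposition~\ref{propsection} gives (i)--(iii), and
the image of $\theta_g$ is Zariski dense in its component. Taking invariants
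when $K$ is not small, we obtain the following.

\begin{cor}\label{corpullback}
The rule $F\mapsto(f_g)$ defines injections
$\theta^*:M_\rho(K)\to\RR_\rho(K)$ that are compatible with products and with
the action of $G(\A_f^p)$.
\end{cor}

\section{A Maximum Principle.}

We next show that a form is largest on the pieces $\ZZ$. The shape of $\HH$
is dictated by the following bound on vanishing orders.

\begin{lemma}\label{lemmult}
Suppose that a nonzero form of bidegree $(\mu,\mu)$ on $\Pj^1\times\Pj^1$
over $\F$ vanishes to order at least $\lambda$ at each of the $p^2+1$ points
$(z,z^p)$ with $z\in\Pj^1(\F_{p^2})$. Then $\mu\ge(h+1)\lambda$.
\end{lemma}
\begin{proof}
Let $C_1$ and $C_2$ be the graph of Frobenius and its transpose. They are
smooth irreducible curves through all these points, and $C_1+C_2$ has
bidegree $(p+1,p+1)$. Write the divisor of the form as $C+n_1C_1+n_2C_2$,
where $C$ contains neither curve, and put $n=n_1+n_2$. Then $C$ has
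multiplicity at least $\lambda-n$ at each point. Intersecting $C$ with
$C_1+C_2$ gives
$$
(p+1)\bigl(2\mu-n(p+1)\bigr)\ge2(p^2+1)\max(\lambda-n,0)
\ge(p+1)^2(\lambda-n).
$$
Thus $2\mu\ge(p+1)\lambda$.
\end{proof}

On $\ZZ$ we use the coordinates $a$, $\xi=\alpha/p$ and $\eta=\beta/p$. The
reduction of a function bounded by $1$ on $\ZZ$ is a polynomial in $\xi,\eta$.
Its coefficients are rational functions of $a$ with poles only in $\Pj^1(\F_p)$.

\begin{lemma}\label{lemhorn}
Let $\phi$ be analytic on $\HH$, with Laurent expansion
$\sum c_{nij}\,a^n\alpha^i\beta^j$ on the part where $|a|<1$.
\begin{enumerate}
\item $|\phi|_\HH=\max(|\phi|_\ZZ,|\phi|_{\DD\cap\HH})$.
\item $|c_{nij}|\,|p|^{i+j}\le|\phi|_\ZZ$.
\item If $|\phi|_\HH\le1$, the coefficient of $\xi^i\eta^j$ in the reduction
of $\phi$ on $\ZZ$ vanishes to order at least $h(i+j)$ at $a=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
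Write $\phi=\sum\phi_{ij}(a)(a^h\xi)^i(a^h\eta)^j$. Each norm of $\phi$ is
the maximum of the corresponding norms of the functions $\phi_{ij}$ on
$\HH_0$. By the Mittag-Leffler decomposition,
$\phi_{ij}=\phi^++\sum_{n\ge1}c_na^{-n}$, where $\phi^+$ is analytic on
$\{|a|\le1,\ |1-a^{p-1}|=1\}$. The norm of $\phi_{ij}$ on $\HH_0$ is the
maximum of $|\phi^+|$ and the $|c_n|r^{-n}$. Its norm on $|a|=1$ is the
maximum of $|\phi^+|$ and the $|c_n|$. This gives (1) and (2). In (3) we have
$|c_n|\le r^n<1$, so $\bar\phi_{ij}=\bar\phi^+$ is regular at $0$.
\end{proof}

For $f\in\RR_k(K)$ put $\|f\|=\max_g|f_g|_\ZZ$. By Lemmas~\ref{lemstable}
and~\ref{lemdomain}, $|f_g|_\ZZ$ depends only on the $U_1$-orbit of $g$, and
there are finitely many orbits.

\begin{prop}\label{propmax}
For $f\in\RR_k(K)$ and all $g$ we have $|f_g|_\Omega\le\|f\|$.
\end{prop}
\begin{proof}
By Lemma~\ref{lemhorn}(1) it suffices to bound $|f_g|_\DD$. Scale $f$ so that
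$|f_g|_\DD=1$. Choose a nonzero homogeneous part $P$, of degree $\mu$, of the
reduction of $f_g$ on the cone $\det x=0$. Sending a matrix of rank one to
its image and kernel makes $P$ a form of bidegree $(\mu,\mu)$ on
$\Pj^1\times\Pj^1$.

For $A\in\SL(2,\Z_{p^2})$ the element $\kappa=\smallmat A00{A^\sigma}$ of
$U_2$ acts by $(f_g|\kappa)(X)=f_g(AX(A^\sigma)^{-1})$. The orbit of $E$
under these elements is the set of points in Lemma~\ref{lemmult}. After
replacing $g$ by some $g\kappa$, we may therefore assume that the order
$\lambda$ of $P$ at $E$ satisfies $(h+1)\lambda\le\mu$.

Local coordinates at $E$ are $\alpha/a$ and $\beta/a$. So the Laurent
expansion of $f_g$ on $\DD\cap\HH$ has a term $c\,a^n\alpha^i\beta^j$ with
$i+j=\lambda$, $n+i+j=\mu$ and $|c|\,r^\mu=1$. By Lemma~\ref{lemhorn}(2),
\[
\|f\|\ge|c|\,|p|^\lambda=r^{(h+1)\lambda-\mu}\ge1 .\qedhere
\]
\end{proof}

\section{Growth of Dimensions.}

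A direct calculation shows that $n(t)\in U_0$ acts by
\begin{equation}\label{eqn}
(a,\alpha,\beta)\mapsto\frac{(a,\alpha,\beta)}{1+ta},\qquad
\det j(n(t),X)=1+ta .
\end{equation}

\begin{lemma}\label{lemorders}
Let $f\in\RR_k(K)$ with $\|f\|\le1$. Let $C$ be the coefficient of
$\xi^i\eta^j$ in the reduction of $f_g$ on $\ZZ$, and put $e=i+j$. Then $C$
has order at least $he$ at $0$ and at $\infty$, and order at least $he-k-e$
at each point of $\F_p^\times$. The space of such functions has dimension
$\max\bigl(0,(p-1)(k-he)+1\bigr)$.
\end{lemma}
\begin{proof}
The bound at $0$ follows from Proposition~\ref{propmax} and
Lemma~\ref{lemhorn}(3). By~\eqref{eqw} the corresponding coefficient of
$f_{gw}$ is $\pm C(-1/a)$, which gives the bound at $\infty$.
By~\eqref{eqn} the coefficient of $f_{gn(t)}$ is
$(1+ta)^{-k-e}\,C\bigl(a/(1+ta)\bigr)$. Its order at $\infty$ is at least
$he$, which gives the bound at $1/t$. Finally $C$ has no other poles, and
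$(p-1)(k+e)-(p+1)he=(p-1)(k-he)$.
\end{proof}

\begin{prop}\label{propgrowth}
Each $\RR_k(K)$ is finite dimensional. If $K$ is a principal congruence
subgroup of level at least $3$, then
$$
\limsup_{k\to\infty}\ \frac{\dim\RR_k^0(K)}{\dim M_k^0(K)}\le2 .
$$
\end{prop}
\begin{proof}
Restricting the $f_g$ to $\ZZ$, for one $g$ in each $U_1$-orbit, embeds
$\RR_k(K)$ isometrically in a finite sum of copies of the ring of functions
on $\ZZ$. This Banach space has an orthonormal basis. By Gaussian elimination
so does each finite dimensional subspace, which therefore has the same
dimension as its reduction. Lemma~\ref{lemorders} bounds the reduction, so
$\RR_k(K)$ is finite dimensional and
$$
\dim\RR_k^0(K)\le H_K\sum_{0\le e\le k/h}(e+1)\bigl((p-1)(k-he)+1\bigr)
\sim H_K\,\frac{(p-1)k^3}{6h^2}.
$$
By~\eqref{eqmass} the right side is $(p^2+1)mk^3/8640$, which is
twice~\eqref{eqclassical}.
\end{proof}

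\section{Main Theorem.}

Let $\mathcal K_M$ be the union over small $K$ of the function fields of the
$Y_K$. Let $\mathcal K_\RR$ be the union of the fields of quotients of
elements of equal weight in the domains $\bigoplus_k\RR_k^0(K)$. Then
$\theta^*$ embeds $\mathcal K_M$ in $\mathcal K_\RR$, equivariantly for
$\Sp(4,\A_f^p)$. This group contains $\Delta=\Sp(4,\Q)\cap K_p$, which is
dense in $\Sp(4,\R)$. Hence:
\begin{itemize}
\item[$(*)$] \emph{A proper closed subvariety of $Y_K$ whose preimage in
$\Half_2$ is stable under $\Delta$ is empty.}
\end{itemize}

\begin{prop}\label{propfield}
We have $\mathcal K_\RR=\mathcal K_M$.
\end{prop}
\begin{proof}
Suppose that three elements of $\mathcal K_\RR$ are linearly independent over
$\mathcal K_M$. Clearing denominators gives independent
$f^{(1)},f^{(2)},f^{(3)}\in\RR^0_{k_0}(K)$ at some principal level $K$. Then
$\dim\RR^0_{k+k_0}(K)\ge3\dim M_k^0(K)$ for all $k$, contrary to
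Proposition~\ref{propgrowth} and~\eqref{eqclassical}. So
$[\mathcal K_\RR:\mathcal K_M]\le2$.

Suppose that $\mathcal K_\RR=\mathcal K_M(\sqrt\varphi)$, where $\varphi$ is
a rational function on some $Y_K$ and is not a square in $\mathcal K_M$.
Since $\Delta$ acts on both fields, $(\varphi\circ\gamma)/\varphi$ is a
square in $\mathcal K_M$ for each $\gamma\in\Delta$. The union of the prime
divisors along which $\varphi$ has odd order is then empty, by $(*)$. So
$\sqrt\varphi$ defines an \'etale double cover of $Y_K$, that is, a character
$\Delta_K\to\{\pm1\}$.

By the congruence subgroup property this character extends continuously to
$KK_p\cap\Sp(4,\A_f)$. The group $K_p\cap\Sp(4,\Q_p)$ is an extension of the
perfect group $\SL(2,\F_p)^2$ by a pro-$p$ group, so the character is trivial
on it. Hence the character is trivial on $\Delta_{K'}$ for some
$K'\subseteq K$. Then $\varphi$ is a square on $Y_{K'}$, a contradiction.
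\end{proof}

Let $T_K\subseteq Y_K(\C_p)$ be the union of the sets $\theta_g(\Omega)$, for
$g$ in the neutral fiber.

\begin{prop}\label{propmeets}
For small $K$, every prime divisor of $Y_K$ meets $T_K$.
\end{prop}
\begin{proof}
Let $\Sigma$ be the set of prime divisors that miss $T_K$. We first show that
$\Sigma$ is finite. Since $\Delta_K$ has finite abelianization, a smooth
compactification of $Y_K$ has irregularity zero. So the Picard group of $Y_K$
is finitely generated. If $\Sigma$ were infinite, some nonconstant rational
function would have its divisor supported on $\Sigma$. Its powers would pull
back to linearly independent elements of $\RR_0^0(K)$, contrary to
Proposition~\ref{propgrowth}.

For $x\in G(\A_f^p)$, the map $\theta_{gx}$ is $\theta_g$ followed by the
action of $x$ on the tower. So the preimage of $T_K$ in $\Half_2$ is
independent of $K$ and stable under $\Delta$. Therefore every component of a
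Hecke translate of a member of $\Sigma$ is again in $\Sigma$. The union of
the finite set $\Sigma$ is then empty, by $(*)$.
\end{proof}

\begin{theorem}[Main Theorem]\label{thmain}
Let $p\ge5$. For every compact open subgroup $K$ of $\GSp(4,\A_f^p)$ and every
algebraic representation $\rho$ of $\GL(2)$, the map
$\theta^*:M_\rho(K)\to\RR_\rho(K)$ is an isomorphism. These isomorphisms
respect products and the action of $\GSp(4,\A_f^p)$.
\end{theorem}
\begin{proof}
By Corollary~\ref{corpullback} we need only prove surjectivity. Taking
invariants, we may assume that $K$ is small. Since $G(\A_f^p)$ permutes the
components transitively, it suffices to treat $f\in\RR^0_\rho(K)$.

The bundle $\det\FF$ is ample. So for large $l$ there are forms
$F_1,\dots,F_{\dim\rho}$ of weight $\rho^\vee\otimes\det^l$ on $Y_K$ that are
a basis at the generic point, and there is a nonzero $F_0\in M_l^0(K)$. The
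quotients $\langle f,\theta^*F_i\rangle/\theta^*F_0$ lie in $\mathcal K_\RR$,
and hence in $\mathcal K_M$ by Proposition~\ref{propfield}. So there are a
normal open subgroup $K'$ of $K$ and a rational section $F$ of $\omega^\rho$
on $Y_{K'}$ whose pullback by $\theta_g$ is $f_g$, for every $g$ in the
neutral fiber at level $K'$.

The maps $\theta_g$ are \'etale and the $f_g$ are analytic, so $F$ is regular
at every point of $T_{K'}$. By Proposition~\ref{propmeets} it has no polar
divisor. Thus $F\in M^0_\rho(K')$. As $f$ is invariant under $K$, the form
$F$ is invariant under $\Delta_K$ and lies in $M^0_\rho(K)$. Finally
$\theta^*F=f$ by Lemma~\ref{lemdomain}.
\end{proof}

Theorem~\ref{thmainintro} is the case $K=K_N$ and $\rho=\det^k$.

\begin{proof}[Proof of Corollary~\ref{corintro}]
Take as lattice the unit ball of $\|\cdot\|$ in $\RR_2(K_N)$. It is Hecke
stable, and its reduction has dimension $\dim M_2(K(N))$. Let $\|f\|\le1$.
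Since $h>2$, Lemma~\ref{lemorders} shows that the reduction of $f_g$ on $\ZZ$
is a function $C_g(a)$ of $a$ alone. It also shows that
$q_g=C_g(a)(da/a)^2$ has poles only in $\Pj^1(\F_p)$, of order at most two.
By~\eqref{eqw} and~\eqref{eqn}, $q_{gn(t)w}$ is the pullback of $q_g$ by
$a\mapsto1/(t-a)$.

By Proposition~\ref{propmax} we can write $f_g=\sum_nP_n(X)$ on $\DD$, where
$P_n$ is homogeneous of degree $n$ with coefficients bounded by $r^{-n}$. Put
$\varepsilon=|p|r^{-3}$, which is less than $1$ because $p\ge7$. Expanding
shows that the following hold up to errors of size at most $\varepsilon$.
\begin{itemize}
\item The polynomial $P_0+P_1$ is unchanged when a multiple of $\det X+p$ is
added to the series.
\item It transforms under $U_2$ by $|_2$, with terms of degree at least two
and terms containing $pB$ omitted.
\item On the curve $\alpha=\beta=0$, $b=p/a$, the Laurent coefficients of
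$a^0$ and $a^1$ in $f_g$ are $P_0$ and $P_1(E)$.
\end{itemize}
So $P_0$ and $P_1(E)$ are integral, by Lemma~\ref{lemhorn}(2). The same
applies to each $g\kappa$. By Lemma~\ref{lemmult} the matrices
$AE(A^\sigma)^{-1}$ span all matrices modulo $p$, so $P_1$ is integral. Let
$v_g\in\VV$ be the reduction of $P_0+P_1$. Then $v_{g\kappa}=v_g|_2\kappa$,
and $C_g(a)=c(v_g)+d(v_g)a+O(a^2)$.

Let $z$ be the coordinate on the line carrying $q_g$. Under $z=1/(t-a)$ the
vector fields $z^2\partial_z$, $z\partial_z$, $\partial_z$ become
$\partial_a$, $(t-a)\partial_a$, $(t-a)^2\partial_a$. The residue theorem for
their products with $q_g$ gives the three equations~\eqref{eqgraph}. So
$v\in\GG(N)$, and $f\mapsto v$ commutes with right translation. If $v=0$ then
each $q_g$ is a quadratic differential on $\Pj^1$ without poles, and so
vanishes. Hence $\|f\|<1$, which proves injectivity on the reduction.
\end{proof}

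\section{Concluding Remarks.}

The curve $\alpha=\beta=0$ in $\Omega$ is a piece of Drinfeld's upper half
plane, on which $w$ and the $n(t)$ act by M\"obius transformations. One might
expect the translates of $\Omega$ to form a subset of the quadric on which an
arithmetic group acts discontinuously, as they do for curves. They do not.
The point with $a=b=0$ and $\alpha=\beta=\sqrt{-p}$ lies in $\DD$, and it is
fixed by the element with $A=\smallmat p00{1/p}$ and $B=0$, which generates
an unbounded subgroup. This is why a form is a family of series and not a
single function.

The radius $r$ is constrained from both sides. The divided powers in
Proposition~\ref{propsection} require $r<|p|^{1/(p-1)}$, and the proof of
Proposition~\ref{propmax} requires $r^{h+1}\ge|p|$. These conditions are
incompatible for $p=2$ and $p=3$, and we have not treated those primes.

The Main Theorem determines $M_2(K(N))$ exactly, but it is not a closed
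formula for its dimension. Corollary~\ref{corintro} keeps only the first
order terms of the series modulo $p$. We have not proved that its inequality
is an equality, and we have not tested it numerically. It would be useful to
know how many terms, and how much $p$-adic precision, suffice to recover the
whole space.

\end{document}
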